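\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fg}{\mathfrak{g}}
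\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mod}{\mathrm{Mod}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator*{\colim}{colim}

\title{Algebraic models for equivariant spectra from equivariant bordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The equivariant Quillen theorem relates complex bordism to equivariant formal groups. We use this relation to describe whole categories of equivariant spectra. For a torus $T$ of rank $r$ and a prime $p$ with $2p-2>n^2+n+r$, the homotopy category of $E(n)$-local $T$-spectra is the derived category of differential sheaves on the moduli stack of $T$-equivariant formal groups of height at most $n$. For every compact Lie group $G$, rational $G$-spectra are modelled by differential objects in an abelian category whose injective dimension is the rank of $G$, as conjectured by Greenlees. The proofs rest on bounds for Euler torsion and on Adams operations which act on the category of $G$-spectra itself.
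\end{abstract}

\maketitle

\section{Introduction}

By Quillen's theorem \cite{Qui} the complex bordism of a spectrum is a quasi-coherent sheaf on the moduli stack of formal groups. At bounded height and large primes these sheaves determine the homotopy category of spectra.

\begin{theorem}[\cite{PP}]\label{franke}
If $2p-2>n^2+n$, then the homotopy category of $E(n)$-local spectra at $p$ is equivalent to the derived category of differential $E(n)_*E(n)$-comodules.
\end{theorem}

This was proposed by Franke \cite{Fra}, following Bousfield's work at height one \cite{Bou}. Weaker forms were obtained in \cite{BSS,Pst}.

For an abelian compact Lie group $A$, Cole, Greenlees and Kriz \cite{CGK00} defined $A$-equivariant formal group laws. The universal one is carried by tom Dieck's bordism spectrum $\MU_A$ \cite{tD70}. This equivariant Quillen theorem is due to Hanke and Wiemeler \cite{HW} for $A=\Z/2$ and to Hausmann \cite{Hau} in general. It has led to an algebraic description of the thick ideals of finite $A$-spectra \cite{HM}, to a Landweber exact functor theorem \cite{Li}, and to a periodicity theorem \cite{BHLM}. One would like to know whether equivariant formal groups also determine the equivariant stable homotopy category, in the sense of Theorem \ref{franke}.

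At height zero there is an older question of this kind, which includes non-abelian groups. Greenlees \cite{Gr06} conjectured that for every compact Lie group $G$, rational $G$-spectra are modelled by differential objects in an abelian category of injective dimension $\rk G$. Apart from finite groups, this is known for tori \cite{GS}, for $O(2)$ and $SO(3)$ \cite{Bar,Ked}, and for some further groups of small rank, see \cite{Gr26} and the references there. For general $G$ there is a model for the toral part \cite{BGK}.

We answer the first question for tori and the second for all groups. For a graded abelian category $\cA$ let $\cD(\cA)$ be the derived $\infty$-category of differential objects in $\cA$. We write $h_m$ for the homotopy $m$-category, so that $h_1$ is the ordinary homotopy category.

\begin{theorem}\label{mainA}
Let $T$ be a torus of rank $r$. Let $\cQ(T)$ be the category of graded quasi-coherent sheaves on the moduli stack of $T$-equivariant formal groups of height at most $n$ over $\Z_{(p)}$. If $m=2p-2-(n^2+n+r)$ is positive, then there is an equivalence
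\[
 h_m\, L_n\Sp^T\ \simeq\ h_m\,\cD(\cQ(T))
\]
under which equivariant bordism corresponds to homology.
\end{theorem}

For example, $E(1)$-local $S^1$-spectra have an algebraic homotopy category at every odd prime. To our knowledge Theorem \ref{mainA} is new whenever $n$ and $r$ are both positive.

\begin{theorem}\label{mainB}
For every compact Lie group $G$ there are a graded abelian category $\cA(G)$ of injective dimension $\rk G$ and an equivalence of $\infty$-categories
\[
 \Sp^G_\Q\ \simeq\ \cD(\cA(G)).
\]
\end{theorem}

The category $\cA(G)$ is glued from rational sheaves on moduli of $H/[H,H]$-equivariant formal groups, where $H$ runs through the subgroups with finite Weyl group. Theorem \ref{mainB} gives the equivalence and the dimension predicted by Greenlees. He also expects a presentation of the abelian model by explicit diagrams of modules over cohomology rings of Weyl groups. We do not derive such a presentation, and we do not claim that our equivalences are monoidal.

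The proof of Theorem \ref{franke} depends on the fact that $E(n)_*E(n)$ lives in degrees divisible by $2p-2$. Equivariantly this sparseness is lost, because Euler classes have degree $-2$. Our substitute is an autoequivalence of the category of $G$-spectra which acts trivially on the abelian model, but rescales the double suspension. We call it an \emph{Adams operation}. In Section \ref{criterion} we show that such an operation, together with finite injective dimension, forces algebraicity.

Two tasks remain, which are formulated in Section \ref{strategy}. The first is to bound the injective dimension. This is done in Sections \ref{abelian} and \ref{general}, starting from a bound on Euler torsion at finite height. The second is to construct the Adams operations, which is done in Section \ref{adams}. For tori they come from power maps on the orbit category, and the equivariant Quillen theorem computes their effect. For general groups they come from the Hodge theory of the complexified orbit category.

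We expect a common generalization of both theorems, for all compact Lie groups at large primes. It would require $p$-local Adams operations for non-abelian groups, which we have not constructed.

\section{Recollections on equivariant bordism}\label{recoll}

Subgroups are always closed. We call $L$ \emph{cotoral} in $H$ if $L$ is normal and $H/L$ is a torus, possibly trivial. We write $\Sp^G$ for the $\infty$-category of genuine $G$-spectra, $\Sph$ for its unit, $D$ for duals and $\Phi^L$ for geometric fixed points. As a presentably symmetric monoidal $\infty$-category, $\Sp^G$ arises from presheaves of spectra on the orbit category $O_G$ by inverting the spheres of complex representations, and $\Phi^L$ extends evaluation at $G/L$ \cite[Appendix C]{GM}.

Fix $p$ and $n$, and put $E=E(n)$, with $E(0)=H\Q$. Spectra are regarded as $G$-spectra by inflation, and $L_n\Sp^G$ is the category of $L_n\Sph$-modules. Thus $L_0\Sp^G=\Sp^G_\Q$.

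\begin{definition}
A \emph{graded abelian category} is a Grothendieck category $\cA$ with an autoequivalence $[1]$. A \emph{parity} is a decomposition of $\cA$ as a product of an even and an odd factor which are interchanged by $[1]$.

Let $\cC$ be a stable $\infty$-category. A homological functor $\cH\colon\cC\to\cA$ with $\cH\Sigma\cong[1]\cH$ is \emph{adapted} if it detects zero objects and every injective of $\cA$ has the form $\cH I$, for an object $I$ with $[X,I]=\Hom(\cH X,\cH I)$ for all $X$.
\end{definition}

The category $\cD(\cA)$ is obtained from the pairs $(M,d\colon M[1]\to M)$ with $d^2=0$ by inverting quasi-isomorphisms. If $\cA$ has finite injective dimension, it is presented by the dg category of those pairs with $M$ injective, and homology $\cD(\cA)\to\cA$ is adapted \cite{Fra,PP}.

Now let $A$ be an abelian compact Lie group. We call an $A$-spectrum \emph{cellular} if it has a finite filtration with quotients $S^{V-W}$, for complex representations $V$ and $W$. We use the following facts.

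\begin{itemize}
\item[(B1)] $\MU_A$ is the colimit of a sequence $\Sph=Y_0\to Y_1\to\cdots$. Each $Y_\alpha$ is the Thom spectrum of $\xi-V$, where $\xi$ is the tautological bundle on the Grassmannian of $(\dim V)$-planes in some $V\oplus V$. By the Schubert decomposition all $Y_\alpha$ and $Y_\beta/Y_\alpha$ are cellular.
\item[(B2)] There are Thom isomorphisms, and Euler classes $e_V$, for complex representations. The fixed points and the geometric fixed points of $\MU_A$ are non-zero wedges of even suspensions of $\MU$. The restriction $\MU^A_*\to\MU^B_*$ is onto. Its kernel is generated by the $e_\chi$, where $\chi$ runs through any generating set of the character group of $A/B$. If $\chi\colon A\to S^1$ is onto, then $e_\chi$ is not a zero divisor. See \cite{tD70,Com,Hau}.
\item[(B3)] Let $\bP$ be the classifying $A$-space for line bundles. For each character $\chi$ it contains the sphere $S^\chi$, joining the points which classify the trivial character and $\chi$. An \emph{orientation} of a homotopy commutative ring $A$-spectrum $Y$ is a class in $\widetilde Y^2(\bP)$ which restricts to a Thom class on each $S^\chi$, and to the suspension of $1$ for trivial $\chi$. Each orientation comes from a ring map $\MU_A\to Y$ \cite{CGK02}.
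\item[(B4)] The ring $\MU^A_*$ carries the universal $A$-equivariant formal group law. The ring $\MU^A_*\MU_A$ carries the universal strict isomorphism of such laws \cite{Hau}.
\end{itemize}

Let $\cC(A)\subset L_n\Sp^A$ consist of the spectra whose geometric fixed points vanish at all subgroups that are not cotoral. Let $R=R_A\in\cC(A)$ be obtained from $E\wedge\MU_A$ by inverting the Euler classes of the non-trivial characters of finite order. We set
\[
 R_*X=\pi^A_*(R\wedge X),\qquad k=R_*\Sph,\qquad \Gamma=R_*R .
\]
By (B1) and \cite[Prop.~2.12]{HS99} there is a filtered system of cellular spectra $P_i$ with $R_*X=\colim\pi^A_*(P_i\wedge X)$. The bordism of a cellular spectrum is finite free on even generators. Hence $k$ is flat over $\MU^A_*$, and $R_*X=k\otimes_{\MU^A_*}\MU^A_*X$. Moreover $(k,\Gamma)$ is an evenly graded flat Hopf algebroid, induced from the one in (B4).

We denote its category of graded comodules by $\cQ(A)$. It has a parity. For a torus we have $\cC(T)=L_n\Sp^T$ and $k=E_*\MU\otimes_{\MU_*}\MU^T_*$, so that by (B4) this is the category $\cQ(T)$ of Theorem \ref{mainA}.

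\begin{lemma}\label{adaptedA}
The functor $R_*\colon\cC(A)\to\cQ(A)$ is adapted. The comodules which are finite free over $k$ generate $\cQ(A)$. The compact objects of $\cC(A)$ form the thick subcategory generated by the images of the spheres $S^{V-W}$.
\end{lemma}

\begin{proof}
If $B$ is cotoral, then $A/B$ is a product of unit spheres of characters. This gives the last assertion. By the Thom isomorphisms, $R_*X=0$ therefore implies $R\wedge X=0$. By (B2) all $E\wedge\Phi^BX$ then vanish, and $X=0$.

Let $\Prim$ denote primitive elements. For every comodule $M$ we have
\[
 M=\Prim(\Gamma\otimes M)=\colim\Hom_\Gamma(R_*DP_i,M)_* ,
\]
which proves the second assertion. If $M$ is injective, then $\Hom_\Gamma(R_*(-),M)$ is represented by some $I$, and the same formula shows $R_*I\cong M$.
\end{proof}

\section{A criterion for algebraicity}\label{criterion}

\begin{definition}
Let $\cH\colon\cC\to\cA$ be adapted. An \emph{Adams operation of weight} $\lambda$ is an autoequivalence $\psi$ of $\cC$, together with a natural isomorphism $\eta\colon\cH\psi\to\cH$ such that $\eta_{\Sigma^2X}=\lambda\cdot\eta_X[2]$.
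\end{definition}

\begin{theorem}\label{crit}
Let $\cH\colon\cC\to\cA$ be adapted, where $\cA$ has a parity and injective dimension at most $d<\infty$. Assume that there is an Adams operation of weight $\lambda$, and that $\cA$ is linear over a subring of $\Q$ in which $\lambda$ and all $\lambda^j-1$ with $0<j<\ell$ are units. If $m=2\ell-d$ is positive, then $h_m\cC\simeq h_m\cD(\cA)$. If $\ell=\infty$, then $\cC\simeq\cD(\cA)$. These equivalences carry $\cH$ to homology.
\end{theorem}

Deducing formality from a grading automorphism is an idea of Sullivan \cite{Sul}, and weights play a similar role in \cite{BSS}. The third step below follows the Goerss--Hopkins argument of \cite{Pst,PP}.

\begin{proof}
\emph{Step 1: a ring spectrum.} Enlarge the universe so that $\cC$ is small. In $\mathrm{Ind}(\cC)$ let $J_+$ be the sum of the objects $I$ with $\cH I$ even and injective, one from each equivalence class. Put
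\[
 J=J_+\oplus\Sigma J_+,\qquad \cR^+=\tau_{\ge0}\End(J_+),\qquad \cR=\tau_{\ge0}\End(J),\qquad \cR_i=\pi_i\cR .
\]
By adaptedness the graded ring $\cR_*$ depends only on $\cA$, and $\End(J_+)$ has even homotopy. An equivalence $\Sigma J\simeq J$ gives a class $u\in\cR_1$. Left and right multiplication by $u$ are bijections $\cR_i\to\cR_{i+1}$ for $i\ge0$.

The maps $\eta_I$ lift to equivalences $\psi I\simeq I$. Their sum turns $\psi$ into an automorphism of the $E_1$-ring $\End(J_+)$, which is multiplication by $\lambda^j$ on $\pi_{2j}$. Thus $\Z$ acts on $\cR^+$ and $\cR$. The block diagonal map $\cR^+\times\cR^+\to\cR$ is equivariant, and bijective on $\pi_0$.

\emph{Step 2: formality in a range.} Put $q=2\ell-1$ and $\cR'=\tau_{\le q}\cR$. We claim that the $E_1$-ring $\cR'$ depends only on $\cA$.

The map $\tau_{\le2j}\cR^+\to\tau_{\le 2j-2}\cR^+$ is functorially a square zero extension \cite[7.4.1]{HA}. Consider an equivariant section of $\tau_{\le2j-2}\cR^+\to\pi_0\cR^+$. The obstruction to lifting it equivariantly lies in the homotopy fixed points of the spectrum of derivations from $\pi_0\cR^+$ to $\Sigma^{2j+1}\pi_{2j}\cR^+$. The generator of $\Z$ acts on this spectrum by $\lambda^j$, so the homotopy fixed points vanish for $0<j<\ell$. We obtain an equivariant ring map $\cR_0\to\cR'$ which is the identity on $\pi_0$. For $\ell=\infty$ we pass to the limit, here and in the next paragraph.

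As an equivariant $\cR_0$-bimodule, $\cR'$ is the sum of its four matrix blocks. Each block has at most $\ell$ non-zero homotopy groups, on which $\psi$ acts by consecutive powers of $\lambda$. Hence there are no equivariant bimodule maps of any degree between different Postnikov layers of a block, and its Postnikov tower splits. In particular there is a bimodule map $\Sigma\cR_1\to\cR'$ which is the identity on $\pi_1$. It extends to a ring map from the tensor algebra
\[
 \bigoplus_{i\ge0}(\Sigma\cR_1)^{\otimes_{\cR_0}i}\longrightarrow\cR' .
\]
Since $\cR_1$ is free on $u$ from either side, this map is bijective on $\pi_i$ for $i\le q$. The claim follows.

The same conclusion holds for the ring spectrum attached to $\cD(\cA)$. Indeed, that ring spectrum comes from a dg algebra with zero differential, so the section and the splitting are given.

\emph{Step 3: reconstruction.} For $N\in\cA$ put $N^\sharp=\bigoplus_I\Hom(N,\cH I)$, where $I$ runs through the chosen summands of $J$. This is an exact, fully faithful, contravariant functor to $\cR_0$-modules. Let $\cM$ be the $\infty$-category of left $\cR'$-modules $M$ such that
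\begin{itemize}
\item the homotopy of $M$ lies in degrees $0,\dots,q$,
\item $\cR_1\otimes_{\cR_0}\pi_iM\to\pi_{i+1}M$ is bijective for $0\le i<q$,
\item $\pi_0M\cong N^\sharp$ for some $N\in\cA$.
\end{itemize}
For $X\in\cC$ put $M_X=\tau_{\ge0}\map(X,J)$. The module $M'_X=\cR'\otimes_\cR M_X$ is the cofibre of $u^{q+1}$ on $M_X$, hence equal to $\tau_{\le q}M_X$. It lies in $\cM$, and $\pi_0M'_X=(\cH X)^\sharp$. We show that $X\mapsto M'_X$ gives an equivalence $h_m\cC^{op}\simeq h_m\cM$. This also applies to $\cD(\cA)$, so it proves the theorem.

If $\cH I$ is injective, then $I$ is a retract of $J$. So $M_I$ is projective and $\Map_\cR(M_I,M_Y)=\Map(Y,I)$. For general $X$ choose a cofibre sequence $X\to I\to X'$ with $\cH X\to\cH I$ injective. Then $M_{X'}\to M_I\to M_X$ is a cofibre sequence. By induction on the injective dimension of $\cH X$ we find that $\Map_\cR(M_X,M_Y)=\Map(Y,X)$, and that $\map_\cR(M_X,-)$ lowers connectivity by at most $d$. Therefore
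\[
 \Map(Y,X)\longrightarrow\Map_\cR(M_X,\tau_{\le q}M_Y)=\Map_{\cR'}(M'_X,M'_Y)
\]
is bijective on $\pi_i$ for $i\le q-d=m-1$.

Finally let $M\in\cM$ with $\pi_0M=N^\sharp$. We realize $M$ by induction on the injective dimension of $N$. Let $N\subset\cH I$ be an injective hull. The surjection $(\cH I)^\sharp\to N^\sharp$ lifts to a map $M'_I\to M$. Its fibre lies in $\cM$ and has $\pi_0=(\cH I/N)^\sharp$. So the fibre is zero or, by induction, of the form $M'_{X'}$. Its map to $M'_I$ comes from a map $I\to X'$, which is surjective under $\cH$. The fibre $X$ of that map satisfies $M'_X\simeq M$.
\end{proof}

\section{The abelian model of a compact Lie group}\label{model}

In this section $n=0$, and $G$ is a compact Lie group. We recall the rational Burnside ring $\cB=\pi_0^G\Sph$ from \cite[Ch.~5]{tD79} and \cite[Ch.~V]{LMS}. It is the ring of locally constant $\Q$-valued functions on a countable compact metric space $\fX=\fX_G$. The points of $\fX$ are the conjugacy classes of subgroups with finite Weyl group, and the topology comes from the Hausdorff metric.

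For any subgroup $L$ let $S$ be a maximal torus of its centralizer. Then $LS/L$ is a maximal torus of the Weyl group $W(L)$, and $LS$ defines a point $\omega(L)\in\fX$. An element $b\in\cB$ has degree $b(\omega(L))$ on $\Phi^L\Sph$. If $L$ is cotoral in $L'$, then $\omega(L)=\omega(L')$.

\begin{lemma}\label{group}
Let $x=(H)\in\fX$ and $L\subset H$. Then $\omega(L)=x$ if and only if $L$ is cotoral in $H$.
\end{lemma}

\begin{proof}
Assume $\omega(L)=x$. The group $L$ is cotoral in some $L'\subset H$ with finite Weyl group in $H$, and $H$ is conjugate to $L'S$ for a torus $S$ centralizing $L'$. So $[H,H]$ is isomorphic to its subgroup $[L',L']$, and the two are equal. Hence $L'$ is normal in $H$, and thus of finite index. Comparing dimensions gives $L'S=L'$, and so $L'=H$. The converse was noted above.
\end{proof}

Fix $x=(H)$ and put $A_x=H/[H,H]$. Let $\Sph_x=\colim e\Sph$, where $e$ runs through the idempotents of $\cB$ with $e(x)=1$. By Lemma \ref{group}, the restriction of $\Sph_x$ to $H$ is concentrated at the cotoral subgroups. These contain $[H,H]$, and $\Phi^{[H,H]}$ identifies the $H$-spectra concentrated at them with $\cC(A_x)$. We get a symmetric monoidal functor
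\[
 f_x^*\colon\Sp^G_\Q\to\cC(A_x),\qquad X\mapsto\Phi^{[H,H]}\,\mathrm{res}^G_H(\Sph_x\wedge X).
\]
Its right adjoint is $f_{x*}Z=\Sph_x\wedge F_H(G_+,Z)$, where $Z$ is inflated to $H$. It preserves colimits and satisfies the projection formula. With the $A_x$-spectra $Y_\alpha$ of (B1) we define
\[
 P_{x,e,\alpha}=e\cdot(G_+\wedge_HDY_\alpha),\qquad R_x=f_{x*}R_{A_x}=\colim_{e,\alpha}DP_{x,e,\alpha}.
\]
Then $s_xX=\pi_*^G(R_x\wedge X)=R_*f_x^*X$ is a homology theory with values in $\cQ(A_x)$. Bordism spectra coinduced from abelian subquotients are also used, for finite groups, in \cite{BHLM}.

Let $\Mod$ be the category of additive presheaves on the homotopy category of compact objects of $\Sp^G_\Q$. It is locally coherent, and homological functors on compact objects extend uniquely to exact, colimit preserving functors on $\Mod$ \cite{Kr00}. The extension $s_x\colon\Mod\to\cQ(A_x)$ is given in degree $i$ by
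\begin{equation}\label{stalk}
 (s_xM)_i=\colim_{e,\alpha}M(\Sigma^iP_{x,e,\alpha}).
\end{equation}

\begin{definition}
Let $\cN\subset\Mod$ be the common kernel of the functors $s_x$. We define $\cA(G)$ as the quotient category $\Mod/\cN$, and $\cH X\in\cA(G)$ as the image of the presheaf $[-,X]$.
\end{definition}

The functors $s_x\colon\cA(G)\to\cQ(A_x)$ are exact, jointly faithful left adjoints. By Beck's theorem an object of $\cA(G)$ is therefore a family of objects of the categories $\cQ(A_x)$, together with descent data.

\begin{lemma}\label{adaptedG}
The functor $\cH\colon\Sp^G_\Q\to\cA(G)$ is adapted.
\end{lemma}

\begin{proof}
Every subgroup is cotoral in one with finite Weyl group. So $\cH$ detects zero objects by Lemma \ref{adaptedA}. For injective $J$ let $I$ represent $\Hom(\cH(-),J)$. Then the presheaf $[-,I]$ is the image of $J$ under the right adjoint of the quotient functor, so that $\cH I\cong J$.
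\end{proof}

\section{Proof of the main theorems}\label{strategy}

The main theorems follow from two results. The first is proved in Sections \ref{abelian} and \ref{general}.

\begin{theorem}\label{step1}
\begin{itemize}
\item[a)] If $n=0$ or $p>n+1$, then $\cQ(A)$ has injective dimension at most $n^2+n+\dim A$.
\item[b)] The category $\cA(G)$ has a parity, and its injective dimension is $\rk G$.
\end{itemize}
\end{theorem}

The second is proved in Section \ref{adams}.

\begin{theorem}\label{step2}
\begin{itemize}
\item[a)] Let $T$ be a torus and let $\kappa$ be a positive integer prime to $p$. Then $R_*\colon L_n\Sp^T\to\cQ(T)$ has an Adams operation of weight $\kappa^{-1}$.
\item[b)] The functor $\cH\colon\Sp^G_\Q\to\cA(G)$ has an Adams operation of weight $4$ or $1/4$.
\end{itemize}
\end{theorem}

To prove Theorem \ref{mainA}, note that $m>0$ implies $p>n+1$. Choose $\kappa$ to be a primitive root modulo $p$. By Lemma \ref{adaptedA} and parts a) of the two theorems, Theorem \ref{crit} applies with $\ell=p-1$ and $d=n^2+n+r$.

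For Theorem \ref{mainB} we use Lemma \ref{adaptedG} and parts b). Now Theorem \ref{crit} applies with $\ell=\infty$ and $d=\rk G$.

\section{Euler torsion and injective dimension for abelian groups}\label{abelian}

Let $A$ be abelian and let $n$ be arbitrary. Up to a Thom isomorphism, multiplication by $e_V$ is a comodule map $M\to M\otimes\cL_V$, where $\cL_V=R_*S^V$ is invertible. So its kernel and image are comodules, and so is $M[e_V^{-1}]$.

For $B\subset A$ let $I_B\subset k$ be generated by the $e_\chi$ with $\chi|_B=1$. By (B2) the ring $k_B=k/I_B$ equals $\pi_*^BR$ and is flat over $E_*$. It vanishes unless $B$ is cotoral. Also $I_B+(e_\chi)=I_{B\cap\ker\chi}$.

Let $\cQ_B$ be the category of comodules killed by $I_B$. For $M\in\cQ_B$ let $\Phi_BM$ be obtained by inverting all $e_\chi$ with $\chi|_B\neq1$, and let $tM$ be the kernel of $M\to\Phi_BM$. Within $\cQ_B$, the symbol $e_V$ will always denote a product of such Euler classes. Let $\cS_B\subset\cQ_B$ consist of the $M$ with $M=\Phi_BM$.

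For cotoral $B$, the category $\cS_B$ is that of comodules for the ring spectrum $E\wedge\Phi^B\MU_A$. The homotopy of this spectrum is free and non-zero over $E_*$. By faithfully flat descent,
\begin{equation}\label{descent}
 N\mapsto\Phi_B(k_B\otimes_{E_*}N)\quad\text{is an equivalence from $E_*E$-comodules to $\cS_B$.}
\end{equation}

Elements which are Euler torsion and infinitely Euler divisible were the main difficulty in \cite{HW}. At finite height they do not occur in any finitely presented comodule.

\begin{lemma}\label{torsion}
If $M\in\cQ_B$ is finitely presented over $k_B$, then some $e_V$ kills $tM$. Consequently $tM\cap e_VM=0$.
\end{lemma}

\begin{proof}
We may assume that $B$ is cotoral. By \eqref{descent} we have $\Phi_BM\cong\Phi_BM'$, where $M'=k_B\otimes N$ and $N$ is finitely generated. As both modules are finitely presented, multiplication by some $e_V$ on $M$ factors through $M'$. So it suffices to treat $M'$.

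By \cite[Theorem D]{HS05}, $N$ has a finite filtration by shifts of the comodules $E_*/(v_0,\dots,v_{h-1})$ with $0\le h\le n$, where $v_0=p$. Since $k_B$ is flat, it suffices to bound the torsion in the rings
\[
 k_B\otimes F,\qquad F=v_h^{-1}E_*/(v_0,\dots,v_{h-1}).
\]
If $\chi|_B$ has infinite order, then $e_\chi$ is injective on $k_B$ with $E_*$-flat cokernel. Hence it is injective on $k_B\otimes F$.

Now let $\chi|_B$ have finite order $a>1$. In $\MU^{S^1}_*$ expand the Euler class of $z^a$ in powers of the Euler class of $z$, and pull back along $\chi$. For every $\nu$ this gives a relation
\[
 \sum_{i\le\nu}c_i\,e_\chi^i\in(e_\chi^{\nu+1})\subset k_B,
\]
where the $c_i$ are the coefficients of the $a$-series. Over $k_B\otimes F$ the formal group has exact height $h$. So the first non-zero coefficient $c_\nu$ is a unit there, and $(e_\chi^\nu)=(e_\chi^{\nu+1})$. The group $B$ has only finitely many characters of finite order. The product of the corresponding powers $e_\chi^\nu$ kills all torsion.
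\end{proof}

\begin{prop}\label{noeth}
Every comodule which is finitely generated over $k$ is a noetherian object of $\cQ(A)$, and is finitely presented over $k$. In particular $R_*X$ is finitely presented for compact $X\in\cC(A)$.
\end{prop}

\begin{proof}
Subgroups satisfy the descending chain condition, so we may prove by induction on $B$ that finitely generated objects of $\cQ_B$ are noetherian. By Lemma \ref{adaptedA} it suffices to consider a chain $N_0\subset N_1\subset\cdots$ of finitely generated subcomodules of a comodule $P$ which is finite free over $k_B$.

Since $E_*$ is noetherian, the chain $\Phi_BN_i$ stabilizes by \eqref{descent}. So we may assume that all $N_i/N_0$ lie in $tM$, where $M=P/N_0$. By Lemma \ref{torsion}, $tM$ embeds in some $M/e_VM$. This quotient has a finite filtration by finitely generated objects of categories $\cQ_{B'}$ with $B'\subsetneq B$. Hence it is noetherian, and the chain stabilizes. The other assertions now follow from Lemma \ref{adaptedA}.
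\end{proof}

We write $M[I_B]$ for the subcomodule killed by $I_B$, and put $F_BM=\Phi_B(M[I_B])$.

\begin{lemma}\label{assoc}
If $M\ne0$, then $F_BM\neq0$ for some cotoral $B$. The left exact functor $F_B\colon\cQ(A)\to\cS_B$ preserves injectives and essential subobjects of injectives.
\end{lemma}

\begin{proof}
Choose $B$ minimal with $M[I_B]\ne0$. Then each $e_\chi$ with $\chi|_B\neq1$ is injective on $M[I_B]$. This proves the first claim.

The functor $M\mapsto M[I_B]$ has an exact left adjoint, so it preserves injectives. It also preserves essential inclusions. It remains to consider $\Phi_B$ and an injective $J\in\cQ_B$.

By Lemma \ref{torsion} and Proposition \ref{noeth}, a finitely generated object of $\cQ_B$ with an essential torsion subobject is itself torsion. So the injective hull of $tJ$ is torsion, and $J=tJ\oplus J'$. For $\chi|_B\neq1$ the injection $J'\to J'\otimes\cL_\chi$ splits. Its cokernel is thus both torsion and torsion free, hence zero. Therefore $\Phi_BJ=J'$ is injective. If $Z\subset J$ is essential, then $\Phi_BZ$ contains $Z\cap J'$, which is essential in $J'$.
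\end{proof}

\begin{proof}[Proof of Theorem \ref{step1} a)]
Let $J^\bullet$ be a minimal injective resolution of a comodule, and let $B$ be cotoral. Choose a basis $\chi_1,\dots,\chi_c$ of the characters of $A/B$, and put $B_i=\ker\chi_1\cap\dots\cap\ker\chi_i$, with $B_0=A$. By (B2) the $e_{\chi_i}$ form a regular sequence which generates $I_B$. We have exact sequences of complexes
\begin{equation}\label{koszul}
 0\to J^\bullet[I_{B_i}]\to J^\bullet[I_{B_{i-1}}]\xrightarrow{\ e_{\chi_i}\ }J^\bullet[I_{B_{i-1}}]\otimes\cL_{\chi_i}\to0 .
\end{equation}
For surjectivity, note that the middle terms are injective in $\cQ_{B_{i-1}}$, and that $e_{\chi_i}$ is injective on the finite free generators of this category.

By induction on $i$, the complex $F_BJ^\bullet$ is exact in degrees above $c$. By Lemma \ref{assoc} it is a minimal injective resolution in $\cS_B$ from degree $c$ on. The category of $E_*E$-comodules has injective dimension $n^2+n$ under our hypothesis \cite{Fra,Pst}. Thus $F_BJ^s=0$ for $s>n^2+n+c$. As $c\le\dim A$, Lemma \ref{assoc} gives $J^s=0$ for $s>n^2+n+\dim A$.
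\end{proof}

The next section needs a projectivity criterion at height zero.

\begin{lemma}\label{proj}
Let $n=0$.
\begin{itemize}
\item[a)] A finitely generated comodule $N$ with $\Tor_1^k(N,k_B)=0$ for all cotoral $B$ is projective over $k$.
\item[b)] If $X\in\cC(A)$ is compact and all $\Phi^BX$ have even homology, then $R_*X$ is even and projective over $k$.
\end{itemize}
\end{lemma}

\begin{proof}
We use graded localization at a homogeneous prime $\fp$. The characters with $e_\chi\in\fp$ are exactly those which are trivial on a certain cotoral subgroup $B$. By \eqref{descent}, $(N/I_BN)_\fp$ is free over $(k_B)_\fp$. If $\Tor_1(N,k_B)_\fp=0$, then a basis lifts to a basis of the finitely presented module $N_\fp$, by Nakayama's lemma. This proves a).

For b) choose $\chi_i$ and $B_i$ as above. The modules $N_i=\pi_*^{B_i}(R\wedge X)_\fp$ are finitely generated, and there are long exact sequences
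\[
 \cdots\to N_{i-1}\xrightarrow{e_{\chi_i}}N_{i-1}\to N_i\to\cdots .
\]
The module $N_c$ is a localization of $\pi_*\Phi^B(R\wedge X)$, so it is even. If $N_i$ is even, then $e_{\chi_i}$ is injective on the even part of $N_{i-1}$ and surjective on the odd part. The odd part then vanishes by Nakayama's lemma. Hence $N_0$ is even, and the $e_{\chi_i}$ form a regular sequence on it. So $\Tor_1(N_0,k_B)=0$, and $N_0$ is free as in a).
\end{proof}

\section{The injective dimension of $\cA(G)$}\label{general}

Again let $n=0$, and let $H_*$ denote rational homology. A compact $P\in\Sp^G_\Q$ is \emph{even} if all $H_*\Phi^LP$ are concentrated in even degrees. Even spectra are closed under extensions, retracts, duals and smash products. A \emph{cover} is a map $P\to\Sph$ whose source and fibre are even.

By Lemma \ref{proj}, $s_xP$ is even and projective if $P$ is even. For a cover, $s_xP\to s_x\Sph$ is therefore onto. So $R_{A_x}\wedge f_x^*P\to R_{A_x}$ has a section, and $s_x(X\wedge P)\to s_xX$ is a split surjection of modules for all $X$.

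\begin{lemma}\label{even}
Let $x=(H)\in\fX$. For all idempotents $e$ with $e(x)=1$ and sufficiently small support the following holds. The spectrum $e\cdot(G_+\wedge_HY)$ is even for each cellular $A_x$-spectrum $Y$, and $P_{x,e,\alpha}\oplus(1-e)\Sph\to\Sph$ is a cover.
\end{lemma}

\begin{proof}
Restriction of Burnside rings is induced by the continuous map $\rho\colon\fX_H\to\fX_G$, $(L)\mapsto\omega(L)$. By Lemma \ref{group} the fibre over $x$ is the single point $(H)$. The condition $(\fg/\fh)^L=0$ is open in $\fX_H$ and holds at $H$. By compactness it holds on $\rho^{-1}(U)$ for some clopen neighbourhood $U$ of $x$. We may also assume that $[G/H]\in\cB$ has no zero on $U$. Let $e$ be supported in $U$.

Suppose that $\omega(L)\in U$. Then $(G/H)^L$ is non-empty. To study one of its components, conjugate so that $L\subset H$ and the component contains the base point. It then equals $C/(C\cap H)$, where $C$ is the identity component of the centralizer of $L$ in $G$. Let $S$ be a maximal torus of the centralizer of $L$ in $H$. Then $(LS)\in\rho^{-1}(U)$, so $S$ fixes no non-zero vector of the tangent space $(\fg/\fh)^L$. Hence $S$ is a maximal torus of $C$, and the component has even rational homology.

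By the Thom isomorphism $e\cdot(G_+\wedge_HS^{V-W})$ is even, which gives the first claim. The fibre of $DY_\alpha\to\Sph$ is cellular. So both maps $P_{x,e,\alpha}\to e\cdot G/H_+\to e\Sph$ are onto under every $H_*\Phi^L$, which gives the second claim.
\end{proof}

From now on the idempotents in $P_{x,e,\alpha}$ are as in this lemma. By \eqref{stalk}, the objects $\cH(\Sigma^iP_{x,e,\alpha})$ generate $\cA(G)$. Under each $s_y$ such a generator is concentrated in degrees congruent to $i$ modulo $2$. Thus every object of $\cA(G)$ is the direct sum of an even and an odd subobject, and $\cA(G)$ has a parity.

\begin{lemma}\label{null}
A presheaf $M$ lies in $\cN$ if and only if the following holds: for every even $P$, every element of $M(\Sigma^iP)$ restricts to zero on $\Sigma^iP\wedge P'$ for some cover $P'\to\Sph$.
\end{lemma}

\begin{proof}
An element with this property generates a quotient of the cokernel of $[-,\Sigma^iP\wedge P']\to[-,\Sigma^iP]$, and this cokernel lies in $\cN$. By \eqref{stalk} the condition is sufficient.

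Conversely let $M\in\cN$. For even $P$ there is a natural isomorphism $s_x(M(P\wedge-))\cong s_xDP\otimes s_xM$, since both sides are exact, preserve colimits and agree on representables. So for each $x$ the given element dies on some $\Sigma^iP\wedge P_{x,e,\alpha}$. Finitely many of the idempotents $e$ cover $\fX$. The sum of the corresponding $P_{x,e,\alpha}$ is the required cover.
\end{proof}

\begin{prop}\label{coherent}
The category $\cA(G)$ is locally coherent, and $\cH X$ is finitely presented for compact $X$.
\end{prop}

\begin{proof}
Call $P_+\oplus\Sigma P_-$ \emph{split} if $P_+$ and $P_-$ are even. We show that each compact $X$ receives a map from a split spectrum which is onto under all $s_y$. Together with Lemma \ref{null}, this shows that $\cN$ is generated by finitely presented presheaves. The proposition then follows from \cite[Section 2]{Kr97}.

Since $\fX$ is compact, it suffices to achieve surjectivity for all $y$ near a given point $x$. Put $X_0=X$. By \eqref{stalk} and Proposition \ref{noeth} we can choose cofibre sequences $X_{i+1}\to P_i\to X_i$, with $P_i$ split and $s_xP_i\to s_xX_i$ onto.

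Fix $m>\dim A_x$. Each $k_B$ has a Koszul resolution of length at most $\dim A_x$, so $s_xX_m$ is projective by Lemma \ref{proj}. Thus $R_x\wedge P_m\to R_x\wedge X_m$ has a section. By compactness, some $X_m\wedge P_{x,e,\alpha}\to X_m$ factors through $P_m$. Hence $s_yX_m$ is a retract of $s_yP_m$ whenever $e(y)=1$. For these $y$ the functor $s_y$ sends the complex
\[
 C_\bullet=(0\to X_m\to P_{m-1}\to\dots\to P_0)
\]
to a complex of projective modules. If it is exact in positive degrees, then descending induction shows that all $s_yP_i\to s_yX_i$ are onto. This exactness holds for $y=x$. We must show that it holds near $x$.

We claim that, for $e(y)=1$, exactness in positive degrees is equivalent to the condition
\begin{equation}\label{acyclic}
 H_*\Phi^LC_\bullet\text{ is exact in degrees above }\rk W(L),\text{ for all $L$ with $\omega(L)=y$.}
\end{equation}
This is a form of the acyclicity lemma of Peskine and Szpiro \cite{PS}. Up to conjugacy, such an $L$ is the preimage of a cotoral subgroup $B\subset A_y$, of codimension $c=\rk W(L)$. By projectivity of the terms,
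\[
 \Phi_B(k_B\otimes s_yC_\bullet)=\Phi_Bk_B\otimes_\Q H_*\Phi^LC_\bullet .
\]
Let $N$ be the highest non-zero homology comodule of $s_yC_\bullet$, in degree $i$. The Koszul resolution shows that the left hand side has no homology above degree $i+c$, and that in degree $i+c$ its homology is a twist of $F_BN$. By Lemma \ref{assoc} this is non-zero for some $B$. The claim follows.

Suppose that \eqref{acyclic} fails for subgroups $L_j$ with $\omega(L_j)\to x$. After passing to a subsequence and conjugating, the $L_j$ converge to a subgroup $L$ which contains them. For a finite $G$-spectrum $Z$ we have $\Phi^{L_j}Z\simeq\Phi^LZ$ for large $j$. For both facts see \cite[Section 2]{BGH}.

If $Z$ is compact in $\Sp^G_\Q$, then $Z\oplus\Sigma Z$ is a rationalized finite spectrum. So $\dim H_*\Phi^{L_j}Z=\dim H_*\Phi^LZ$ for large $j$. Applied to the summands of $\Sph$, this shows $\omega(L)=x$. Applied to the terms of $C_\bullet$ and to the cofibres of its differentials, it shows that $H_*\Phi^{L_j}C_\bullet$ and $H_*\Phi^LC_\bullet$ are exact in the same degrees. Finally $\fg^{L_j}=\fg^L$ for large $j$. So the Lie algebra of $W(L)$ is a quotient of that of $W(L_j)$, and $\rk W(L)\le\rk W(L_j)$. Thus \eqref{acyclic} fails for $y=x$, a contradiction.
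\end{proof}

The ring $\cB$ acts on every object $M$ of $\cA(G)$. Let $M_x=\colim eM$ be the localization at $x$.

\begin{prop}\label{local}
The right adjoint $t_x\colon\cQ(A_x)\to\cA(G)$ of $s_x$ is exact, and $M_x$ is a retract of $t_xs_xM$. Hence $M_x$ has injective dimension at most $\dim A_x$.
\end{prop}

\begin{proof}
Write $x=(H)$, $A=A_x$ and $Z=f_x^*R_x$. For cellular $Y$ we have $\pi^A_*(Z\wedge Y)=s_x(f_{x*}Y)$, which is even by Lemma \ref{even} and duality. So the unit of $Z$ extends over the spectra $Y_\alpha$ to a map $\MU_A\to Z$. Since $Z$ is a ring spectrum, the unit map $Z\to R\wedge Z$ then has a retraction. This has two consequences.

First, $\Lambda=R_*Z$ is a retract of the extended comodule $\Gamma\otimes\Lambda$. Also $\Lambda=\colim s_xDP_{x,e,\alpha}$ is flat. The object $t_xN$ is given by the presheaf $X\mapsto\Hom_\Gamma(s_xX,N)$. By \eqref{stalk} we get $s_yt_xN=0$ for $y\ne x$, and
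\[
 s_xt_xN=\Prim(\Lambda\otimes N).
\]
This is a natural retract of $\Lambda\otimes N$. So $t_x$ is exact.

Second, the Hurewicz map $\pi_*^A(Z\wedge X)\to\Prim(\Lambda\otimes R_*X)$ is bijective for all $X$. Put $M^H=M(G/H_+\wedge-)$. The $H$-fixed base point of $G/H$ defines a natural map $M^H\to t_xs_xM$. For representable $M$ its image under $s_x$ is this Hurewicz map. Since both sides are exact and preserve colimits after applying $s_x$, the map $(M_x)^H\to t_xs_xM$ is an isomorphism in $\cA(G)$ for all $M$.

The composite of restriction and transfer $M_x\to(M_x)^H\to M_x$ is multiplication by $[G/H](x)=|W(H)|\neq0$. This gives the retraction. The last assertion follows from Theorem \ref{step1} a), because $t_x$ is exact and preserves injectives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{step1} b)]
Put $r=\rk G$. We have $\dim A_x\le r$. If equality holds for $x=(H)$, then the identity component $H_0$ is a maximal torus of $G$ and is central in $H$. There are finitely many such points. They are isolated: a nearby point is represented by a subgroup $K\subset H$ which meets all components of $H$, and finiteness of $W(K)$ forces $H_0\subset K$.

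So these points split off factors of $\cA(G)$, of injective dimension at most $r$ by Proposition \ref{local}. Let $M$ lie in the remaining factor. Then all $M_x$ have injective dimension at most $r-1$.

Let $N$ be finitely presented. As $\cA(G)$ is locally coherent, $\Ext^s(N,-)$ commutes with filtered colimits \cite[Appendix B]{Sto}. Hence the localization of the $\cB$-module $\Ext^s(N,M)$ at $x$ is $\Ext^s(N,M_x)$. It follows that $\Ext^s(N,M)=0$ for $s\ge r$.

The homotopy category of compact rational $G$-spectra is essentially countable. So every quotient $N$ of a generator of $\cA(G)$ is the colimit of a sequence of finitely presented objects. The Milnor sequence gives $\Ext^{r+1}(N,M)=0$. By Baer's criterion $M$ has injective dimension at most $r$.

For the lower bound let $x$ be the class of a maximal torus $T$, and put $N=s_x(G_+)\neq0$. As $T$ acts freely on $G$, inverting any non-zero Euler class kills $N$. So $N[I_1]\neq0$ by Lemma \ref{assoc}, where $1$ is the trivial subgroup. The category $\cQ_1=\cS_1$ is semisimple. Hence \eqref{koszul}, applied to a resolution of $k$, shows that $\Ext^r(N[I_1],k[i])\ne0$ for some $i$. Since $\Ext^{r+1}$ vanishes in $\cQ(T)$, this group is a quotient of $\Ext^r(N,k[i])=\Ext^r(\cH(G_+),t_xk[i])$.
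\end{proof}

\section{Construction of Adams operations}\label{adams}

\begin{proof}[Proof of Theorem \ref{step2} a)]
We work $p$-locally. The non-empty morphism spaces of $O_T$ are the tori $\Map(T/K,T/L)=T/L$ for $K\subset L$, and composition is multiplication. So the $\kappa$-th power maps define a functor $\mu\colon O_T\to O_T$ which is the identity on objects. It is a $p$-local homology equivalence on morphism spaces. Hence $\mu^*$ is a symmetric monoidal autoequivalence of presheaves of $p$-local spectra.

Next we construct a map $\gamma\colon\bP\to\mu^*\bP$. For an orbit $T/K$ consider the topological groupoid whose objects are the characters of $T$, and whose morphisms $\chi\to\chi'$ are the $T$-maps from $T/K$ to the unit sphere $S(\chi'\chi^{-1})$. It is equivalent to the groupoid of equivariant Hermitian line bundles on $T/K$. Its classifying space is therefore a model for $\bP^K$, natural in the orbit, with a strictly commutative product.

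Evaluation at the base point identifies each non-empty morphism space with $S^1$. An orbit map $t\in T/L$ acts on it by multiplication with $(\chi'\chi^{-1})(t)$. Let $\gamma$ be the identity on objects and $z\mapsto z^\kappa$ on morphisms. This is a map $\bP\to\mu^*\bP$, and it has the following properties.
\begin{itemize}
\item It respects the product and the points $\chi$.
\item On each $\bP^K$ it is bijective on $\pi_0$ and multiplication by $\kappa$ on $\pi_2$. So it is a $p$-local stable equivalence.
\item On the morphisms from the trivial character to $\chi$ it is a map $S(\chi)\to\mu^*S(\chi)$, of degree $\kappa$ on non-empty fixed sets. So it restricts to a $p$-local stable equivalence $S^\chi\to\mu^*S^\chi$.
\end{itemize}
By the last point $\mu^*$ extends to a symmetric monoidal autoequivalence $\psi$ of $p$-local $T$-spectra. It fixes inflated spectra, so it preserves $L_n\Sp^T$.

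For a homotopy commutative ring spectrum $Y$, the functor $\psi$ and the map $\gamma$ give natural isomorphisms $\pi^T_*Y\cong\pi^T_*\psi Y$ and $Y^*(\bP)\cong(\psi Y)^*(\bP)$. These respect products, coproducts and evaluation at characters. In other words, they identify the equivariant formal groups.

Let $y$ be the orientation of $\MU_T$, and let $y'$ be the corresponding class for $\psi\MU_T$. It restricts to a Thom class on each $S^\chi$, and to $\kappa$ times the standard class on $S^2$. By (B3) there is a ring map $\phi\colon\MU_T\to\psi\MU_T$ with $\phi(y)=\kappa^{-1}y'$.

Under our identifications, $\phi$ and $\phi\wedge\phi$ induce endomorphisms of $\MU^T_*$ and $\MU^T_*\MU_T$. They carry the universal formal group to itself and divide its one, respectively two, coordinates by $\kappa$. The automorphism $g$ given by multiplication with $\kappa^j$ in degree $2j$ has the same effect. By the equivariant Quillen theorem (B4), both endomorphisms equal $g$. In particular $\phi$ is an equivalence, by the Thom isomorphisms and the argument of Lemma \ref{adaptedA}.

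We obtain a natural bijection
\[
 \theta_X\colon\MU^T_*(\psi X)\xrightarrow{\ \phi\ }\pi^T_*(\psi\MU_T\wedge\psi X)\cong\MU^T_*X .
\]
It commutes with suspension, and it respects the module and comodule structures up to $g$. Define $\eta_X=\kappa^{-\lfloor i/2\rfloor}\theta_X$ in degree $i$. This is an isomorphism of comodules, and $\eta_{\Sigma^2X}=\kappa^{-1}\eta_X[2]$. Base change to $k$ finishes the proof.
\end{proof}

For non-abelian groups there are no power maps, and we use Hodge theory instead. Let $\cV$ be the category of complex algebraic varieties, and let $\beta\colon\cV\to\Sp_\Q$ be the symmetric monoidal functor of rational chains. Cirici and Horel \cite[Sections 4--6]{CH} lift $\beta$ to a symmetric monoidal functor of $\infty$-categories with values in graded complexes, such that the grading splits the weight filtration on homology. Consequently $\beta$ has a symmetric monoidal automorphism $\sigma$ which acts by $2^i$ on $H_i$ of each smooth projective variety.

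Let $G_\C$ be the complexification of $G$. A $G_\C$-variety $Z$ defines a rational $G$-spectrum $Z_+$ with $\Phi^LZ_+=\beta(Z^L)$.

\begin{lemma}\label{hodge}
There is a symmetric monoidal autoequivalence $\psi$ of $\Sp^G_\Q$, with symmetric monoidal equivalences $\Phi^L\simeq\Phi^L\psi$ and with equivalences $\psi Z_+\simeq Z_+$ natural in $G_\C$-varieties $Z$. The composite $\Phi^LZ_+\simeq\Phi^L\psi Z_+\simeq\Phi^LZ_+$ is $\sigma^\epsilon$, for a fixed sign $\epsilon$.
\end{lemma}

\begin{proof}
Let $\cO$ be the category of $G_\C$-varieties $S\times G_\C/L_\C$, with $S\in\cV$ and $L\subset G$. Write $\cP(-)$ for presheaves of spaces. Restriction along $S\times G_\C/L_\C\mapsto S$ gives a functor $\pi\colon\cP(\cV)\to\cP(\cO)$. Restriction along $S\mapsto S\times G_\C/L_\C$ gives a retraction $\mathrm{ev}_L$ of $\pi$. Both preserve products and colimits. The left adjoint $\pi(-)\times G_\C/L_\C$ of $\mathrm{ev}_L$ is $\cP(\cV)$-linear. A $G_\C$-variety $Z$ defines an object of $\cP(\cO)$, and $\mathrm{ev}_LZ=Z^L$.

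Taking complex points extends to a colimit preserving functor $\cP(\cO)\to\cP(O_G)$. It preserves finite products, because its value at $G/L$ is the realization of $\mathrm{ev}_L$. We obtain a symmetric monoidal functor
\begin{equation}\label{pushout}
 \cP(\cO)\otimes_{\cP(\cV),\,\beta}\Sp_\Q\longrightarrow\mathrm{Fun}(O_G^{op},\Sp_\Q).
\end{equation}
Base change of the adjunction above shows that the objects $G_\C/L_\C$ are compact generators of the source, with mapping spectra $\beta((G_\C/L'_\C)^L)$. By the polar decomposition, $G/L'\to G_\C/L'_\C$ is a $G$-homotopy equivalence. Hence \eqref{pushout} is an equivalence.

The source of \eqref{pushout} is a pushout of presentably symmetric monoidal $\infty$-categories. The automorphism $\sigma$ of the leg $\beta$ induces an automorphism $\psi$ of this pushout, under $\cP(\cO)$ and under $\Sp_\Q$.

Evaluation at $G/L$ is the map out of the pushout given by $\beta\,\mathrm{ev}_L$, the identity of $\Sp_\Q$, and the identification $\beta\,\mathrm{ev}_L\pi=\beta$. Composing with $\psi$ changes this identification by $\sigma^{\pm1}$. So $\sigma^{\pm1}$, applied to $\beta\,\mathrm{ev}_L$, is an equivalence between evaluation and its composite with $\psi$.

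Finally, the sphere $S^U$ of a complex representation is the cofibre of the map of varieties $\C P(U)\to\C P(U\oplus\C)$. So it is fixed by $\psi$, and all the data extend to $\Sp^G_\Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{step2} b)]
Let $\psi$ be as in Lemma \ref{hodge}, and put $\lambda=4^\epsilon$. The functor $\psi$ preserves even spectra and covers. By Lemma \ref{null} it preserves $\cN$. So it induces an autoequivalence $\bar\psi$ of $\cA(G)$ with $\bar\psi\cH=\cH\psi$. It acts trivially on $\cB$, since it preserves degrees on geometric fixed points.

Let $x=(H)$, and let $\mathrm{Gr}$ be the Grassmannian belonging to $Y_\alpha$. By Atiyah duality, $G_+\wedge_HDY_\alpha$ is the Thom spectrum of the virtual bundle $V-\xi-\xi^*\otimes((V\oplus V)/\xi)$ over $G_\C\times_{H_\C}\mathrm{Gr}$. We use the tautological exact sequence and the fact that each $H$-representation is a summand of a $G$-representation. They allow us to write this virtual bundle topologically as $\zeta-U$, with an algebraic $G_\C$-bundle $\zeta$ and a $G$-representation $U$. Thus
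\[
 P_{x,e,\alpha}\simeq e\cdot S^{-U}\wedge\big(\C P(\zeta\oplus\C)/\C P(\zeta)\big).
\]
For $P=P_{x,e,\alpha}$, Lemma \ref{hodge} therefore provides an equivalence $u_P\colon\psi P\to P$.

Let $K$ have finite Weyl group. Then $(G_\C/H_\C)^K$ is finite, so the $K$-fixed sets of the varieties just used are smooth and projective. Hence $u_P$ induces multiplication by $\lambda^j$ on $H_{2j}\Phi^KP$. For the suspensions we set
\[
 u_{\Sigma^iP}=\lambda^{\lfloor i/2\rfloor}\,\Sigma^iu_P .
\]
Then for all spectra $Q=\Sigma^iP_{x,e,\alpha}$, the map $u_Q$ induces $\lambda^{\lfloor a/2\rfloor}$ on $H_a\Phi^KQ$.

We claim that the maps $\cH u_Q$ are natural for all morphisms $f\colon\cH Q\to\cH Q'$ of $\cA(G)$ between these generators. Let $y=(K)\in\fX$, and let $\varphi_K$ be the exact extension of $H_*\Phi^K$ to $\Mod$. With $A=A_y$ we have
\[
 \Phi_A(s_yM)=\Phi_Ak\otimes_\Q\varphi_KM .
\]
So $\varphi_K$ descends to $\cA(G)$, and $\varphi_K\bar\psi\cong\varphi_K$ by Lemma \ref{hodge}. The map $\varphi_K(f)$ preserves degrees. Hence the difference
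\[
 \delta=\cH u_{Q'}\circ\bar\psi f-f\circ\cH u_Q
\]
satisfies $\varphi_K\delta=0$, and so $\Phi_As_y\delta=0$. The module $s_yQ'$ is projective, and the Euler classes of non-trivial characters are not zero divisors in $k$. So $s_yQ'$ embeds in $\Phi_As_yQ'$, and $s_y\delta=0$. This holds for all $y$. Thus $\delta=0$, as claimed.

By the Gabriel--Popescu theorem, a natural isomorphism between colimit preserving functors on a Grothendieck category extends uniquely from a full subcategory of generators. We obtain an isomorphism $\eta\colon\bar\psi\to\mathrm{id}$. The relation $\eta_{M[2]}=\lambda\,\eta_M[2]$ holds on the generators by construction, and hence for all $M$. This finishes the proof of Theorem \ref{step2}.
\end{proof}

\end{document}
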